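\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Nevanlinna's problem on zeros and poles]
{Nevanlinna's problem on zeros and poles for meromorphic functions of genus one}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Nevanlinna's conjecture states that, among meromorphic functions of a given non-integer order $\rho$, the Lindel\"of function has the fewest zeros and poles relative to its characteristic. We prove the conjecture for all meromorphic functions of order $7/4\le\rho<2$, and deduce the sharp bound for the deficiency sum of entire functions of these orders.

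For $1<\rho\le 3/2$ we prove the conjecture when the counting function or the characteristic is regularly varying. Both results follow from one inequality for bounded harmonic functions in the disk.
\end{abstract}

\subjclass[2020]{Primary 30D35; Secondary 30D15, 30C80.}
\keywords{meromorphic functions, deficient values, Lindel\"of function}

\maketitle

\section{Introduction and main results}

Let $f$ be a meromorphic function in $\mathbb C$ of non-integer order $\rho<\infty$. We write $T(r)=T(r,f)$ for its Nevanlinna characteristic, and put
$$N(r)=N(r,0,f)+N(r,\infty,f),\qquad K(f)=\limsup_{r\to\infty}\frac{N(r)}{T(r)}.$$
In 1929 Nevanlinna \cite{Nev} showed that $K(f)$ has a positive lower bound depending only on $\rho$, and asked for the best one. This bound controls deficiencies, since $\delta(0,f)+\delta(\infty,f)\le 2-K(f)$.

The {\bf Lindel\"of function} $L_\rho$ is the canonical product with zeros $(j/\rho)^{1/\rho}$, $j\ge1$. For this function $N(r)\sim r^\rho$, and the indicator is
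\begin{equation}\label{ind}
h_\rho(\theta)=\frac{\pi\rho\cos\rho(\pi-\theta)}{\sin\pi\rho},\qquad 0\le\theta\le2\pi
\end{equation}
(see \cite[Chapters I, II]{Levin}). Its characteristic is asymptotic to $r^\rho/k(\rho)$, where, with $q=[\rho]$,
$$
k(\rho)=\begin{cases}
\dfrac{|\sin\pi\rho|}{q+|\sin\pi\rho|},& q<\rho\le q+\frac12,\\[2.2ex]
\dfrac{|\sin\pi\rho|}{q+1},& q+\frac12\le\rho<q+1.
\end{cases}
$$

{\it {\bf Nevanlinna's conjecture} asserts that $K(f)\ge k(\rho)$ for every meromorphic function $f$ of order $\rho$.}

Edrei and Fuchs proved the conjecture for $\rho<1$ \cite{EF60}, and found the correct order of magnitude of the bound for all $\rho$ \cite{EF59}. Hellerstein and Williamson \cite{HW} proved it for entire functions with zeros on one ray. By the Fourier series method, Miles and Shea \cite{MS} obtained the general estimate $K(f)\ge 0.9\,|\sin\pi\rho|/(\rho+1)$ for $\rho>1$. Miles \cite{Miles} showed that there is $\rho_0>1$ such that the conjecture holds when $1<\rho<\rho_0$ and $N(r)\sim cr^\rho$ with $c>0$.

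We consider the orders $1<\rho<2$, with no restriction on the arguments of the zeros and poles. Recall that a positive measurable function $V$ is {\bf regularly varying of index $\rho$} if $V(tr)/V(r)\to t^\rho$ as $r\to\infty$, for each $t>0$. Given such $V$, we set
$$\sigma_N=\limsup_{r\to\infty}\frac{N(r)}{V(r)},\qquad
\overline\sigma_T=\limsup_{r\to\infty}\frac{T(r)}{V(r)},\qquad
\underline\sigma_T=\liminf_{r\to\infty}\frac{T(r)}{V(r)}.$$

\begin{theorem}\label{T1}
Let $7/4\le\rho<2$, let $f$ be a meromorphic function of order $\rho$, and let $V$ be regularly varying of index $\rho$. Then
$$\sigma_N\ge k(\rho)\,\overline\sigma_T.$$
\end{theorem}

Since $V$ can be adapted to $f$, this settles the conjecture for these orders.

\begin{corollary}\label{C1}
Let $7/4\le\rho<2$.
\begin{enumerate}
\item[(i)] Every meromorphic function $f$ of order $\rho$ satisfies
$$K(f)\ge k(\rho)=\tfrac12|\sin\pi\rho|.$$
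\item[(ii)] Every entire function $f$ of order $\rho$ satisfies
$$\sum_{a\in\mathbb C\cup\{\infty\}}\delta(a,f)\le 2-\tfrac12|\sin\pi\rho|.$$
\end{enumerate}
In both statements equality holds for $f=L_\rho$.
\end{corollary}

On the whole first half of the interval $(1,2)$ we obtain the sharp inequality for the lower type of $T$.

\begin{theorem}\label{T2}
Let $1<\rho\le3/2$, let $f$ be a meromorphic function of order $\rho$, and let $V$ be regularly varying of index $\rho$. Then
$$\sigma_N\ge k(\rho)\,\underline\sigma_T.$$
\end{theorem}

This extends the theorem of Miles to all $\rho\le3/2$, under a weaker regularity assumption.

\begin{corollary}\label{C2}
Let $f$ be a meromorphic function of order $1<\rho\le3/2$. If $N$ or $T$ is regularly varying of index $\rho$, then
$$K(f)\ge k(\rho)=\frac{|\sin\pi\rho|}{1+|\sin\pi\rho|}.$$
Equality holds for $f=L_\rho$.
\end{corollary}

The lower type in Theorem \ref{T2} cannot in general be replaced by the upper type.

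\begin{theorem}\label{T3}
Let $V(r)=r^{3/2}$. There is a meromorphic function of order $3/2$ with $\sigma_N<k(3/2)\,\overline\sigma_T$.
\end{theorem}

\begin{rem}
We do not prove the conjecture in full. We have not removed the regularity assumption from Corollary \ref{C2}, and we make no claim for $3/2<\rho<7/4$ or for $\rho>2$.
\end{rem}

In the proofs we test $\log|f|$ against its sign on a circle, and compare this sign with a symmetric function that has the same mean and the same size of the first Fourier coefficient. Lemma \ref{key} bounds what a single zero or pole can gain over a zero on the positive ray. For $\rho\ge7/4$ the total gain is too small to matter. For $\rho\le3/2$ we remove it by averaging over the circles and applying Plancherel's theorem.

Throughout the paper $1<\rho<2$.

\section{Reduction to a problem on bounded functions}

Let $E(w)=(1-w)e^w$, and let $\mathcal S$ be the class of measurable $2\pi$-periodic functions with values in $[-1,1]$. For $s\in\mathcal S$ put
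$$c_n=c_n(s)=\frac1{2\pi}\int_0^{2\pi}s(\theta)e^{-in\theta}\,{\rm d}\theta,\qquad
\Phi_s(z)=c_0+2\sum_{n\ge1}c_nz^n,$$
so that $U_s=\re\Phi_s$ is the Poisson integral of $s$. Define
$$g_s(w)=\frac1{2\pi}\int_0^{2\pi}s(\theta)\log\bigl|E(e^{i\theta}/w)\bigr|\,{\rm d}\theta,\qquad w\ne0.$$
We write $t_*=\min(t,1/t)$. Expanding the logarithm, we get
\begin{equation}\label{series}
g_s(te^{i\omega})=-\re\sum_{n\ge2}\frac{c_ne^{in\omega}}{n\,t^n},\qquad t\ge1,
\end{equation}
and, for all $t>0$,
\begin{equation}\label{g}
g_s(te^{i\omega})=c_0\log^+\frac1t+\frac{\re(c_1e^{i\omega})}{t}
-\frac12\int_0^{t_*}\bigl(U_s(\tau e^{i\omega})-c_0\bigr)\frac{{\rm d}\tau}{\tau}.
\end{equation}
Since $\sum|c_n|^2\le1$, the function $g_s$ is continuous, and
\begin{equation}\label{size}
|g_s(w)|\le C\min(|w|^{-1},|w|^{-2})
\end{equation}
with an absolute constant $C$.

A {\bf configuration} is a pair of Borel functions $\eps:(0,\infty)\to\{-1,1\}$ and $\omega:(0,\infty)\to\mathbb R$. It describes a zero ($\eps=1$) or a pole ($\eps=-1$) at each point $te^{i\omega(t)}$. Put
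$$I(s;\eps,\omega)=\rho^2\int_0^\infty\eps(t)\,g_s\bigl(te^{i\omega(t)}\bigr)\,t^{\rho-1}\,{\rm d}t,$$
and let $\eps_u(t)=\eps(ut)$, $\omega_u(t)=\omega(ut)$.

\begin{lemma}\label{red}
Let $\nu$ be a probability measure with compact support in $(0,\infty)$, and let $B\ge0$. Suppose that
$$\int I(s_u;\eps_u,\omega_u)\,{\rm d}\nu(u)\le B$$
for every configuration and every jointly measurable family $s_u\in\mathcal S$. If $f$ has order $\rho$ and $V$ is regularly varying of index $\rho$, then
$$\limsup_{R\to\infty}\frac1{V(R)}\int T(Ru)\,u^{-\rho}\,{\rm d}\nu(u)\le\frac{1+B}2\,\sigma_N.$$
\end{lemma}

\begin{proof}
We may assume that $\sigma_N<\infty$. Multiplication of $f$ by a monomial changes $T$ and $N$ by $O(\log r)$, so we may also assume that $f(0)=1$. Then
$$f(z)=e^{cz}\prod_jE(z/z_j)^{\eps_j},\qquad \eps_j=\pm1,$$
and, by Jensen's formula,
\begin{equation}\label{Jensen}
2T(r)=N(r)+\frac1{2\pi}\int_0^{2\pi}\bigl|\log|f(re^{i\theta})|\bigr|\,{\rm d}\theta.
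\end{equation}
Given $R$, put $s_u(\theta)=\sign\log|f(Rue^{i\theta})|$ and
$$H_{\pm1}(w)=\int\Bigl(\log^+\frac u{|w|}\pm g_{s_u}\Bigl(\frac wu\Bigr)\Bigr)u^{-\rho}\,{\rm d}\nu(u),\qquad
M(t)=\max_{|w|=t,\ \eps=\pm1}H_\eps(w).$$
By \eqref{Jensen},
\begin{equation}\label{sumM}
2\int T(Ru)\,u^{-\rho}\,{\rm d}\nu(u)\le\sum_jM(|z_j|/R)+O(R).
\end{equation}

The identity
$$\log^+\frac1{|w|}\pm g_s(w)=\frac1{2\pi}\int_0^{2\pi}(1\pm s(\theta))\log\bigl|E(e^{i\theta}/w)\bigr|\,{\rm d}\theta$$
shows that $H_{\pm1}$ are subharmonic in $\mathbb C\setminus\{0\}$. Hence $M$ is a convex function of $\log t$. By \eqref{size}, $0\le M(t)\le C_\nu\min(t^{-1},t^{-2})$. Therefore, for some positive measure $\mu$,
\begin{equation}\label{mu}
M(t)=\int\log^+\frac vt\,{\rm d}\mu(v),\qquad
\mu([t,\infty))\le M(t/e)\le e^2C_\nu\min(t^{-1},t^{-2}).
\end{equation}
The sum in \eqref{sumM} equals $\int N(Rv)\,{\rm d}\mu(v)$.

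Fix a small $\gamma>0$. By Potter's bounds \cite[Theorem 1.5.6]{BGT}, there is $t_0$ such that
$$N(Rv)\le(\sigma_N+\gamma)V(R)\max(v^{\rho-\gamma},v^{\rho+\gamma})\qquad\text{for } R\ge t_0,\ Rv\ge t_0.$$
Since $N$ vanishes near the origin, the range $Rv<t_0$ contributes $O(R)$, and $R=o(V(R))$. By \eqref{mu} and $1<\rho<2$, the integral $\int v^\rho\,{\rm d}\mu$ is bounded uniformly in $R$, and
$$\int\bigl(\max(v^{\rho-\gamma},v^{\rho+\gamma})-v^\rho\bigr)\,{\rm d}\mu(v)\to0\quad\text{as }\gamma\to0,$$
also uniformly in $R$. Thus it suffices to show that $\int v^\rho\,{\rm d}\mu\le1+B$.

The functions $H_{\pm1}$ are continuous, so there is a configuration with $M(t)=H_{\eps(t)}(te^{i\omega(t)})$. By Fubini's theorem,
$$\int v^\rho\,{\rm d}\mu(v)=\rho^2\int_0^\infty M(t)\,t^{\rho-1}\,{\rm d}t
=1+\int I(s_u;\eps_u,\omega_u)\,{\rm d}\nu(u)\le1+B.\qedhere$$
\end{proof}

\section{Comparison with two arcs}\label{arcs}

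Since $I(-s;-\eps,\omega)=I(s;\eps,\omega)$, it is enough to consider $s\in\mathcal S$ with $c_0\ge0$. Put
$$a=c_0,\qquad b=|c_1|,\qquad \alpha=\frac{\pi a}2.$$
For a given mean, $|c_1|$ is largest when $s=1$ on an arc and $s=-1$ elsewhere. This gives $\pi b/2\le\cos\alpha$. Hence there are $\varphi\ge\psi\ge0$ with
\begin{equation}\label{phipsi}
\varphi+\psi=\frac\pi2-\alpha,\qquad \sin\varphi-\sin\psi=\frac{\pi b}2.
\end{equation}
In particular, $\varphi\le\pi/2$ and $\psi\le\pi/4$. On $[-\pi,\pi]$ define
$$s^*(\theta)=\begin{cases}1,&\psi<|\theta|<\pi-\varphi,\\-1,&\text{otherwise.}\end{cases}$$
Then $c_0(s^*)=a$ and $c_1(s^*)=b$. Such functions are the classical extremals in Markov's moment problem \cite{KN}.

The indicator \eqref{ind} equals $\rho^2\int_0^\infty\log|E(e^{i\theta}/t)|\,t^{\rho-1}{\rm d}t$ and has mean $1$. Therefore
\begin{equation}\label{J}
J(\varphi,\psi):=I(s^*;1,0)=\frac1{2\pi}\int_0^{2\pi}s^*h_\rho\,{\rm d}\theta
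=\frac{2\bigl(\sin\rho\varphi-\sin\rho(\pi-\psi)\bigr)}{|\sin\pi\rho|}-1.
\end{equation}

Fix $\eps=\pm1$ and $\omega\in\mathbb R$, and put
\begin{gather*}
X=b-\eps\re(c_1e^{i\omega})\ge0,\qquad \eta=1-4\sin\varphi\sin\psi\le1,\\
\Delta(\tau)=\frac12\Bigl(\bigl(U_{s^*}(\tau)-a\bigr)-\eps\bigl(U_s(\tau e^{i\omega})-a\bigr)\Bigr).
\end{gather*}
Since $a\ge0$, formula \eqref{g} gives
\begin{equation}\label{comp}
\eps g_s(te^{i\omega})\le g_{s^*}(t)-\frac Xt+\int_0^{t_*}\Delta(\tau)\,\frac{{\rm d}\tau}\tau.
\end{equation}

\begin{lemma}\label{key}
For $0<\tau<1$,
$$\Delta(\tau)\le\frac2\pi\arctan\Bigl(\frac\pi2\cdot\frac{X\tau}{1-\eta\tau^2}\Bigr).$$
\end{lemma}

\begin{proof}
If $a=1$, then $\Delta=0$. Let $a<1$. After a rotation of $s$ we may assume that $c_1=b$. Put
$$S=\sin\alpha,\qquad y=\cos\omega,\qquad
\beta=\frac{\pi b}{2\cos\alpha}=\frac{\sin\frac{\varphi-\psi}2}{\sin\frac{\varphi+\psi}2}\in[0,1].$$
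Then $X=b(1-\eps y)$. Since $1-S=2\sin^2\frac{\varphi+\psi}2$, we also have
\begin{equation}\label{eta}
\eta=1-2(1-S)(1-\beta^2).
\end{equation}

{\it Step 1: the region of values.}
The formula
$$\exp\Bigl(\frac{i\pi}2\Omega(v)\Bigr)=\frac{e^{i\alpha}+iv}{1-ie^{i\alpha}v}$$
defines the conformal map $\Omega$ of the unit disk onto the strip $|\re w|<1$ with $\Omega(0)=a$ and $\Omega'(0)=\frac4\pi\cos\alpha$. Let $\gd D=\arctan\sinh D$, and define $D(v)$ by
$$\frac\pi2\re\Omega(v)=\gd D(v).$$
The hyperbolic metric of the strip $|\re w|<\pi/2$ is $|{\rm d}w|/\cos\re w$, so $D$ is the signed distance to its middle line. In particular, $D$ is $1$-Lipschitz in the metric $2|{\rm d}v|/(1-|v|^2)$. Taking arguments in the definition of $\Omega$, we find
\begin{equation}\label{D}
\sinh D(v)=\frac{(1+|v|^2)S+2\re v}{(1-|v|^2)\cos\alpha}.
\end{equation}
Put $D_0=D(0)$, so that $\sinh D_0=\tan\alpha$. For real $t$, \eqref{D} gives $D(\tanh\frac t2)=D_0+t$.

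We have $\Phi_s=\Omega\circ v_s$, where $v_s$ is a self-map of the disk with $v_s(0)=0$ and $v_s'(0)=\beta$. By the Schwarz--Pick lemma for $v_s(z)/z$ (Rogosinski's lemma), the point $e^{-i\omega}v_s(\tau e^{i\omega})$ lies in the closed disk with diameter $[v_-,v_+]$, where
$$v_\pm=\tau\,\frac{\beta\pm\tau}{1\pm\beta\tau}=\tanh\frac{m\pm\ell}2,\qquad
e^{\ell\pm m}=\frac{1\pm2\beta\tau+\tau^2}{1-\tau^2}.$$
Here $m,\ell\ge0$, and this disk has hyperbolic center $\tanh\frac m2$ and hyperbolic radius $\ell$. We record that
\begin{equation}\label{ml}
\begin{gathered}
(1-\tau^2)e^\ell\sinh m=2\beta\tau,\\
(1-\tau^2)e^\ell=\sqrt{(1+\tau^2)^2-4\beta^2\tau^2}\ge1+\tau^2-2\beta^2\tau^2.
\end{gathered}
\end{equation}
Write
$$D\bigl(e^{i\omega}\tanh\tfrac m2\bigr)=D_0+u-x,\qquad u,x\ge0,\quad u+x=m.$$
Then
\begin{equation}\label{range}
\gd(D_0+u-x-\ell)\le\frac\pi2U_s(\tau e^{i\omega})\le\gd(D_0+u-x+\ell).
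\end{equation}

Next, we claim that $v_{s^*}(\tau)=v_-$, so that
\begin{equation}\label{star}
\frac\pi2U_{s^*}(\tau)=\gd(D_0+u+x-\ell).
\end{equation}
If $\psi=0$, then $\beta=1$ and $v_{s^*}(z)=z$, as required. If $\psi>0$, then
$$\exp\Bigl(\frac{i\pi}2\Phi_{s^*}(z)\Bigr)
=e^{i\alpha}\,\frac{(1+ze^{i\varphi})(1-ze^{i\psi})}{(1+ze^{-i\varphi})(1-ze^{-i\psi})}$$
is a rational function of degree two which is purely imaginary on the unit circle. So $v_{s^*}$ is a Blaschke product of degree two. It has real coefficients, since $s^*$ is even. Thus $v_{s^*}(z)=z(\beta\pm z)/(1\pm\beta z)$. The lower sign holds because $U_{s^*}(\tau)\to-1$ as $\tau\to1$. This proves the claim.

Finally, put
$$Q(t)=\cosh t+S\sinh t=\cos\alpha\,\cosh(D_0+t).$$
By \eqref{D}, $\cos\alpha\,\sinh(D_0+u-x)=S\cosh m+y\sinh m$. Comparing this with $\cos\alpha\,\sinh(D_0\pm m)=S\cosh m\pm\sinh m$, we get
\begin{equation}\label{y}
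(1-y)\sinh m=2Q(u)\sinh x,\qquad (1+y)\sinh m=2Q(-x)\sinh u.
\end{equation}

{\it Step 2: a lower bound for $Q$.}
Put $\Pi=1-S+Se^{-\ell}$. We claim that
\begin{equation}\label{Q}
Q(t)\ge1,\qquad Q(t-\ell)\ge\Pi\qquad\text{for }t\ge0.
\end{equation}
The first inequality is clear. For the second, write
$$Q(t-\ell)-Se^{-\ell}=\Bigl(\frac{1+S}2e^t-S\Bigr)e^{-\ell}+\frac{1-S}2e^{\ell-t}.$$
The right-hand side is at least $(1-S)\cosh(t-\ell)\ge1-S$.

In the next two steps we prove that
\begin{equation}\label{goal}
\frac\pi2\Delta(\tau)\le\arctan\frac{(1-\eps y)\cos\alpha\,\sinh m}{2\Pi}.
\end{equation}
We use the identities
$$\tan\frac{\gd A\mp\gd B}2=\frac{\sinh\frac{A\mp B}2}{\cosh\frac{A\pm B}2},$$
which follow from $\tan(\frac12\gd A)=\tanh\frac A2$.

{\it Step 3: the case $\eps=1$.}
By \eqref{range} and \eqref{star}, $\frac\pi2\Delta(\tau)$ does not exceed the arctangent of
$$\frac{\sinh x}{\cosh(D_0+u-\ell)}=\frac{(1-y)\cos\alpha\,\sinh m}{2Q(u)Q(u-\ell)},$$
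where we used \eqref{y}. Now \eqref{Q} gives \eqref{goal}.

{\it Step 4: the case $\eps=-1$.}
Put $d=|x-\ell|$ and $Y=\sinh u+S(\cosh u-\cosh d)$. By \eqref{range} and \eqref{star}, $\frac\pi2\Delta(\tau)\le\chi-\alpha$, where $|\chi|<\pi/2$ and
$$\tan\chi=\frac{\sinh(D_0+u)}{\cosh d}=\tan\alpha+\frac Y{\cos\alpha\,\cosh d}.$$
If $Y\le0$, then $\chi\le\alpha$ and \eqref{goal} holds. Let $Y>0$. Then $u>0$, $0<\chi-\alpha<\pi/2$, and
$$\tan(\chi-\alpha)=\frac{Y\cos\alpha}{\cosh d+SY}.$$
By the convexity of $\cosh$, we have $0<Y\le(1+S(u-d))\sinh u$, and hence $(\sinh u)/Y\ge1-S(u-d)$. By the convexity of $\sinh$ on $[0,\infty)$,
$$\frac{\sinh u}Y(\cosh d+SY)\ge\cosh d+S\bigl(\sinh u-(u-d)\cosh d\bigr)\ge Q(d).$$
Together with \eqref{y}, this yields
$$\tan(\chi-\alpha)\le\frac{\cos\alpha\,\sinh u}{Q(d)}=\frac{(1+y)\cos\alpha\,\sinh m}{2Q(-x)Q(d)}.$$
If $x\le\ell$, then $Q(-x)Q(d)=Q(d-\ell)Q(d)\ge\Pi$ by \eqref{Q}. If $x>\ell$, then
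$$Q(-x)Q(d)=\frac{\cos^2\alpha}2\bigl(\cosh(2D_0-\ell)+\cosh(2x-\ell)\bigr)\ge Q(-\ell)Q(0)\ge\Pi.$$
So \eqref{goal} holds in this case too.

{\it Step 5: conclusion.}
By \eqref{ml} and \eqref{eta},
$$(1-\tau^2)e^\ell\,\Pi\ge(1-S)(1+\tau^2-2\beta^2\tau^2)+S(1-\tau^2)=1-\eta\tau^2.$$
Hence $(\sinh m)/(2\Pi)\le\beta\tau/(1-\eta\tau^2)$. Since $(1-\eps y)\beta\cos\alpha=\pi X/2$, the lemma follows from \eqref{goal}.
\end{proof}

\section{Proof of Theorem \ref{T1} and Corollary \ref{C1}}

Let $7/4\le\rho<2$ and $\varsigma=|\sin\pi\rho|$, so that $k(\rho)=\varsigma/2$. By Lemma \ref{red}, with $\nu$ the unit mass at $1$, it suffices to prove that
\begin{equation}\label{goal1}
I(s;\eps,\omega)\le\frac4\varsigma-1
\end{equation}
for all configurations and all $s\in\mathcal S$ with $c_0\ge0$. We keep the notation $\varphi,\psi,\eta$ of Section \ref{arcs}, and write $x_+=\max(x,0)$.

{\it Step 1: the gain over $J(\varphi,\psi)$.}
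For $0\le t<1$, differentiation shows that
$$F(t):=\frac2\pi\max_{z\ge0}\Bigl(\arctan\frac z{1-t^2}-z\Bigr)
=\frac2\pi\bigl(\arcsin t-t\sqrt{1-t^2}\bigr)
=\frac4\pi\int_0^t\frac{\tau^2\,{\rm d}\tau}{\sqrt{1-\tau^2}}.$$
The last expression gives $F(\lambda t)\le\lambda^3F(t)$ for $0\le\lambda\le1$. By Lemma \ref{key},
$$\Delta(\tau)-X\tau\le F\bigl(\tau\sqrt{\eta_+}\bigr)\le\eta_+^{3/2}F(\tau).$$
Since $t_*\le1/t$, inequality \eqref{comp} implies
$$\eps g_s(te^{i\omega})\le g_{s^*}(t)+\eta_+^{3/2}\int_0^{t_*}F(\tau)\,\frac{{\rm d}\tau}\tau.$$
We integrate this against $\rho^2t^{\rho-1}{\rm d}t$ and obtain
\begin{equation}\label{gain}
I(s;\eps,\omega)\le J(\varphi,\psi)+G(\rho)\,\eta_+^{3/2},
\end{equation}
where
$$G(\rho)=\rho\int_0^1F(\tau)(\tau^{-\rho}-\tau^\rho)\frac{{\rm d}\tau}\tau
=\frac4\pi\int_0^1(\tau^{-\rho}+\tau^\rho-2)\frac{\tau^2\,{\rm d}\tau}{\sqrt{1-\tau^2}}.$$
The function $G$ is increasing and convex on $[1,2]$, with
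$$G(1)=\frac{20}{3\pi}-2<\frac18,\qquad G(2)=\frac34.$$
Consequently, $G(9/5)\le\frac15\cdot\frac18+\frac45\cdot\frac34=\frac58$.

{\it Step 2: the deficit of $J(\varphi,\psi)$.}
Put
$$\varphi_0=\frac\pi{2\rho},\quad \psi_0=\pi-3\varphi_0,\quad
x=\Bigl(1-\frac\varphi{\varphi_0}\Bigr)_+,\quad y=\Bigl(1-\frac\psi{\psi_0}\Bigr)_+,\quad z=x+y.$$
Note that $\pi/4\le\rho\psi_0<\pi/2$ and $\cos\rho\psi_0=\varsigma$. The concavity of the sine gives
\begin{equation}\label{cos}
1-\cos\lambda t\ge\lambda^2(1-\cos t),\qquad 0\le\lambda\le1,\quad 0\le t\le\pi.
\end{equation}
By \eqref{J}, \eqref{cos} and the Cauchy--Schwarz inequality,
\begin{align*}
\frac4\varsigma-1-J(\varphi,\psi)
&=\frac2\varsigma\bigl(2-\cos\rho(\varphi-\varphi_0)-\cos\rho(\psi-\psi_0)\bigr)\\
&\ge\frac2\varsigma\bigl(x^2+(1-\varsigma)y^2\bigr)
\ge\frac{2(1-\varsigma)}{\varsigma(2-\varsigma)}\,z^2.
\end{align*}
The coefficient of $z^2$ decreases in $\varsigma$. For $7/4\le\rho\le9/5$ we have $\varsigma\le1/\sqrt2$, so it exceeds $0.64>5/8$. For $9/5\le\rho<2$ we have $\varsigma<0.6$, so it exceeds $0.95>3/4$. In both cases,
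\begin{equation}\label{deficit}
\frac4\varsigma-1-J(\varphi,\psi)\ge G(\rho)\,z^2.
\end{equation}

{\it Step 3: the inequality $\eta_+^{3/2}\le z^2$.}
Since $\eta\le1$, we may assume that $z\le1$. We have $\pi/4<\varphi_0\le2\pi/7$, so $0.5<\sin^2\varphi_0<0.612$ and
$$4\sin\varphi_0\sin\psi_0=4\sin^2\varphi_0\,(3-4\sin^2\varphi_0)>\frac43.$$
The sine is increasing and concave on $[0,\pi/2]$. Hence $\sin\varphi\ge(1-x)\sin\varphi_0$ and $\sin\psi\ge(1-y)\sin\psi_0$. It follows that
$$\eta\le1-\frac43(1-x)(1-y)\le1-\frac43(1-z)\le z^{4/3},$$
where the last step uses the convexity of $z^{4/3}$.

Together with \eqref{gain} and \eqref{deficit}, this gives \eqref{goal1} and proves Theorem~\ref{T1}.\hfill$\Box$

\medskip
We turn to Corollary \ref{C1}. Since $\rho$ is not an integer, $N$ has order $\rho$. By Valiron's theorem on proximate orders \cite[Chapter I, Sect.~12]{Levin}, there is a regularly varying $V$ of index $\rho$ with $\sigma_N=1$. Take $r_j\to\infty$ with $N(r_j)\sim V(r_j)$. Theorem \ref{T1} gives $k(\rho)T(r_j)\le(1+o(1))N(r_j)$, which proves (i).

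If $f$ is entire of finite order, the lemma on the logarithmic derivative yields the standard estimates \cite[Chapter 2]{Hayman}
$$\sum_{j=1}^nm(r,a_j,f)\le m(r,0,f')+O(\log r),\qquad T(r,f')\le T(r,f)+O(\log r)$$
for distinct $a_1,\dots,a_n\in\mathbb C$. Hence $\sum_{a\in\mathbb C}\delta(a,f)\le\delta(0,f')=1-K(f')$. Since $f'$ has order $\rho$, (ii) follows from (i).

For $L_\rho$ we have $K=k(\rho)$, $\delta(0)=1-k(\rho)$ and $\delta(\infty)=1$, so both bounds are attained.\hfill$\Box$

\section{Proof of Theorem \ref{T2} and Corollary \ref{C2}}

Let $\rho=1+\delta$, where $0<\delta\le1/2$. Consider the kernel
$$W(t)=\frac1t-\artanh t_*,\qquad t>0,\quad t\ne1.$$
For $1<\re\zeta<3$, termwise integration gives
$$\int_0^\infty W(t)\,t^{\zeta-1}\,{\rm d}t=-\sum_{n=1,3,5,\dots}\frac2{n^2-\zeta^2}=-\frac\pi{2\zeta}\tan\frac{\pi\zeta}2.$$
For real $\xi$,
$$\Bigl|\tan\frac{\pi(\rho+i\xi)}2\Bigr|^2=\frac{\cosh\pi\xi+\cos\pi\delta}{\cosh\pi\xi-\cos\pi\delta}.$$
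Since $\cos\pi\delta\ge0$, this is largest at $\xi=0$. Thus, although $W$ changes sign,
\begin{equation}\label{mult}
\Bigl|\rho^2\int_0^\infty W(t)\,t^{\rho-1+i\xi}\,{\rm d}t\Bigr|\le
p_0:=\rho^2\int_0^\infty W(t)\,t^{\rho-1}\,{\rm d}t=\frac{\pi\rho}2\cot\frac{\pi\delta}2.
\end{equation}

Put
$$\varphi_0=\frac\pi{2\rho},\qquad \kappa=\sin\varphi_0\in\Bigl[\frac{\sqrt3}2,1\Bigr],\qquad b_0=\frac{2\kappa}\pi.$$

\begin{lemma}\label{stab}
If $b,\varphi,\psi$ are as in \eqref{phipsi}, then
$$J(\varphi,\psi)+\frac{p_0}{2b_0}(b-b_0)^2\le\frac2{k(\rho)}-1.$$
\end{lemma}

\begin{proof}
Put $A=\sin\varphi_0-\sin\varphi$, $B=\sin\psi$ and $\mu=\rho(1+\cos\pi\delta)/4$. After multiplication by $\frac12\sin\pi\delta$, the assertion takes the form
\begin{equation}\label{stab1}
\frac\mu\kappa(A+B)^2\le(1-\sin\rho\varphi)+\sin\pi\delta\,(1-\cos\rho\psi)+\cos\pi\delta\,\sin\rho\psi.
\end{equation}
Let $x=|1-\varphi/\varphi_0|\le1$. On $[0,\pi/2]$ the function $\sin t$ increases and $(\sin t)/t$ decreases, so $|A|\le\kappa x$. By \eqref{cos},
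$$1-\sin\rho\varphi=1-\cos\frac{\pi x}2\ge x^2\ge\frac{A^2}{\kappa^2},\qquad
1-\cos\rho\psi\ge\frac{\rho^2}4(1-\cos2\psi)=\frac{\rho^2}2B^2.$$
Since $\psi\le\pi/4$, we also have $\sin\rho\psi\ge B\ge\sqrt2\,B^2$. So the right-hand side of \eqref{stab1} is at least $A^2/\kappa^2+\lambda B^2$, where
$$\lambda=\lambda(\delta)=\frac{(1+\delta)^2}2\sin\pi\delta+\sqrt2\cos\pi\delta.$$
By the Cauchy--Schwarz inequality, it remains to check that
\begin{equation}\label{stab2}
\mu\Bigl(\kappa+\frac1{\lambda\kappa}\Bigr)\le1.
\end{equation}

The function $\lambda$ is concave on $[0,1/2]$, because
$$\lambda''=\Bigl(1-\frac{\pi^2\rho^2}2\Bigr)\sin\pi\delta+\bigl(2\pi\rho-\sqrt2\,\pi^2\bigr)\cos\pi\delta<0.$$
Also, $\lambda(0)=\sqrt2$, $\lambda(2/5)>1.36$ and $\lambda(1/2)=9/8$. The expression $\kappa+1/(\lambda\kappa)$ is convex in $\kappa$, so it suffices to bound it at $\kappa=\sqrt3/2$ and $\kappa=1$.
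\begin{itemize}
\item If $\delta\le2/5$, then $\lambda>1.36$ and $\kappa+1/(\lambda\kappa)<1.74$, while
$$\mu=\frac\rho2\cos^2\frac{\pi\delta}2\le\frac12e^{\delta-\pi^2\delta^2/4}\le\frac12e^{1/\pi^2}<0.56.$$
\item If $\delta\ge2/5$, then $\lambda\ge9/8$ and $\kappa+1/(\lambda\kappa)<1.9$, while $\mu\le\frac38(1+\cos\frac{2\pi}5)<0.5$.
\end{itemize}
In both cases \eqref{stab2} holds.
\end{proof}

Now fix a configuration and put
$$p(u)=\rho^2\int_0^\infty\eps(ut)e^{i\omega(ut)}\,W(t)\,t^{\rho-1}\,{\rm d}t.$$
Let $s\in\mathcal S$ have $c_0\ge0$. Lemma \ref{key} gives $\Delta(\tau)\le X\tau/(1-\tau^2)$. By \eqref{comp}, for any sign $\eps$ and any angle $\omega$,
$$\eps g_s(te^{i\omega})\le g_{s^*}(t)-\bigl(b-\eps\re(c_1e^{i\omega})\bigr)W(t).$$
Integrating, we get
$$I(s;\eps_u,\omega_u)\le J(\varphi,\psi)+b\bigl(|p(u)|-p_0\bigr).$$
The inequality $b|p|\le\frac{b_0}{2p_0}|p|^2+\frac{p_0}{2b_0}b^2$ can be written as
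$$b(|p|-p_0)\le\frac{b_0}{2p_0}\bigl(|p|^2-p_0^2\bigr)+\frac{p_0}{2b_0}(b-b_0)^2.$$
Hence, by Lemma \ref{stab},
\begin{equation}\label{point}
I(s;\eps_u,\omega_u)\le\frac2{k(\rho)}-1+\frac{b_0}{2p_0}\bigl(|p(u)|^2-p_0^2\bigr).
\end{equation}
Neither side changes when $(s,\eps)$ is replaced by $(-s,-\eps)$. So \eqref{point} holds for every $s\in\mathcal S$.

It remains to average over $u$. We have
$$p(e^y)=\int_{\mathbb R}Z(y+x)\,w(x)\,{\rm d}x,\qquad
Z(x)=\eps(e^x)e^{i\omega(e^x)},\quad w(x)=\rho^2W(e^x)e^{\rho x}.$$
The function $w$ is integrable and decays exponentially at $\pm\infty$. By \eqref{mult}, its Fourier transform is bounded by $p_0$.

Given $L\ge1$, split $Z$ into its restrictions to $[0,L]$ and to the complement. By Plancherel's theorem, the contribution of the first part to $p(e^y)$ has $L^2$-norm at most $p_0\sqrt L$. For $0\le y\le L$, the contribution of the second part is at most $\int_{|x|\ge\min(y,L-y)}|w(x)|\,{\rm d}x$, and the norm of this function in $L^2[0,L]$ is bounded independently of $L$. Therefore,
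$$\frac1L\int_0^L|p(e^y)|^2\,{\rm d}y\le p_0^2+\frac{C_\rho}{\sqrt L}$$
for every configuration.

Let ${\rm d}\nu={\rm d}u/(Lu)$ on $[1,e^L]$. By \eqref{point}, Lemma \ref{red} applies with $B=2/k(\rho)-1+O(L^{-1/2})$. Since $V(Ru)/V(R)\to u^\rho$, Fatou's lemma gives
$$\underline\sigma_T\le\liminf_{R\to\infty}\frac1{V(R)}\int T(Ru)\,u^{-\rho}\,{\rm d}\nu(u)
\le\Bigl(\frac1{k(\rho)}+O(L^{-1/2})\Bigr)\sigma_N.$$
Letting $L\to\infty$, we obtain Theorem \ref{T2}.\hfill$\Box$

\medskip
To deduce Corollary \ref{C2}, take $V=N$ or $V=T$. In the first case $\sigma_N=1$ and $\underline\sigma_T=1/K(f)$. In the second case $\sigma_N=K(f)$ and $\underline\sigma_T=1$.\hfill$\Box$

\section{Proof of Theorem \ref{T3}}

Let $\rho=3/2$, so that $k(\rho)=1/2$. Let $s=1$ for $|\theta|<2\pi/3$ and $s=-1$ on the rest of $[-\pi,\pi]$. By \eqref{J}, $I(s;1,0)=J(\pi/3,0)=3$. The Fourier coefficients of $s$ are $c_n=\frac2{\pi n}\sin\frac{2\pi n}3$, so $c_3=0$ and $c_4>0$. By \eqref{series},
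$$-g_s(it)-g_s(t)=\frac{c_4}{2t^4}+O(t^{-5}),\qquad t\to\infty.$$
Hence we can fix $\Lambda$ so large that
$$\gamma:=\rho^2\int_\Lambda^{2\Lambda}\bigl(-g_s(it)-g_s(t)\bigr)t^{\rho-1}\,{\rm d}t>0.$$

Put $t_j=(j/\rho)^{1/\rho}$, $R_n=e^{n^2}$ and $\mathcal A=\bigcup_{n\ge1}[\Lambda R_n,2\Lambda R_n]$. The function
$$f(z)=\prod_{t_j\notin\mathcal A}E\Bigl(\frac z{t_j}\Bigr)\Big/\prod_{t_j\in\mathcal A}E\Bigl(\frac z{it_j}\Bigr)$$
has order $3/2$, and $N(r)\sim r^\rho$. By \eqref{Jensen},
$$2T(R_n)\ge N(R_n)+\sum_{t_j\notin\mathcal A}g_s\Bigl(\frac{t_j}{R_n}\Bigr)-\sum_{t_j\in\mathcal A}g_s\Bigl(\frac{it_j}{R_n}\Bigr).$$
Divide by $R_n^\rho$ and let $n\to\infty$. The sums become Riemann sums for the measure $\rho^2t^{\rho-1}{\rm d}t$, and \eqref{size} controls their tails at $0$ and $\infty$. Since $R_{n+1}/R_n\to\infty$, only the interval $[\Lambda,2\Lambda]$ of the set $R_n^{-1}\mathcal A$ remains in the limit. We get
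$$2\overline\sigma_T\ge1+I(s;1,0)+\gamma>4.$$
Thus $k(3/2)\,\overline\sigma_T>1=\sigma_N$.\hfill$\Box$

\end{document}
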